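# Transport noise without noise: smooth solutions of the 2D Euler equations are dense in path space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p<2$, the smooth solutions of the unforced Euler equations on $\mathbb T^2$ are dense among all continuous paths of mean-zero, divergence-free $L^p$ vector fields. For a smooth target, the vorticities can be kept bounded in $L^1$. The Lagrangian flow can also be prescribed. Consequently, the Euler equations with Stratonovich transport noise, together with their characteristics, are an almost sure limit of the deterministic Euler equations, with no forcing and no damping. The only randomness is the initial position of one small vortex dipole.

## 1. Introduction

Write $\mathbb T^2=\mathbb C/\Lambda$ with $\Lambda=\mathbb Z+i\mathbb Z$, and put $x\cdot y=\operatorname{Re}(\bar xy)$ and $\nabla^\perp=i\nabla$. Let $G$ be the Green function of $-\Delta$, and let $K=-\nabla^\perp G$. The kernel $K$ is odd, and near $0$ it differs from $K_0(x)=i/(2\pi\bar x)$ by a smooth function. The Euler equations are
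$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad \textstyle\int\omega=0. \tag{1.1}$$
Smooth data give unique global smooth solutions. We denote the flow of $u$ by $\Phi_t$, and fix $T>0$.

### 1.1 The problem and previous results

Splitting the initial vorticity into large scales $\Xi_0$ and small scales $\xi_0$ turns (1.1) into
$$\partial_t\Xi+u\cdot\nabla\Xi=0,\qquad \partial_t\xi+u\cdot\nabla\xi=0,\qquad u=K*(\Xi+\xi). \tag{1.2}$$
Transport-noise models replace $K*\xi$ by a white noise:
$$d\Xi+(K*\Xi)\cdot\nabla\Xi\,dt+\sum_k\sigma_k\cdot\nabla\Xi\circ dW^k=0. \tag{1.3}$$
Can (1.3) be obtained from the deterministic system (1.2)? Flandoli and Luo [FL, §1.2], discussing the same splitting for Navier–Stokes, call the validity of this replacement "a major open problem".

Flandoli and Pappalettera [FP1, FP2] derive (1.3) after adding strong damping and strong additive noise to the equation for $\xi$. With the full nonlinearity [FP2], they assume $\sum_k\sigma_k\cdot\nabla\operatorname{curl}\sigma_k=0$. Later work treats three dimensions, the Itô–Stokes drift, fractional noise and boundaries [DP, DH, LS, LT, DHM]. In all of it, the fast variable is driven by external randomness. Cotter, Gottwald and Holm [CGH] instead postulate a chaotic fast dynamics. The derivation of eddy viscosity in [FGL] starts from (1.3).

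Two kinds of flexibility are known for the Euler equations.

* Convex integration [DS] approximates essentially arbitrary fields by rough *weak* solutions; see [IO, Theorem A.1]. Recent two-dimensional schemes use fast dipoles as building blocks [BCK, Li]. They do not produce smooth solutions.
* Point vortices can be steered by an *external control*, such as a vortex moved at will [DG] or a boundary flux [AHY].

To our knowledge, no earlier result makes smooth unforced solutions follow an arbitrary field, or obtains (1.3) from (1.2).

### 1.2 Results

Let $L^p_\sigma$ be the space of mean-zero, divergence-free fields in $L^p(\mathbb T^2)$.

**Theorem 1 (density).** *Let $1\le p<2$, $v\in C([0,T];L^p_\sigma)$ and $\varepsilon>0$.*

*(a) There is a $C^\infty$ solution of (1.1) with $\sup_{t\le T}\|u(t)-v(t)\|_{L^p}<\varepsilon$.*

*(b) If $v$ is smooth, one can also require $\|\omega(t)\|_{L^1}\le C(v)$, independently of $\varepsilon$.*

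*(c) For finitely many targets with the same $v(0)$, the initial vorticities can be taken of the form*
$$\omega_{\rm bg}+\omega_{\rm dip}(\cdot-is),\qquad -\varepsilon<s<\varepsilon, \tag{1.4}$$
*where $\omega_{\rm dip}$ is supported in a disc of radius $\varepsilon$ and only $s$ depends on the target.*

For example, every smooth mean-zero Navier–Stokes solution, with any viscosity, is a limit of smooth Euler solutions with $L^1$-bounded vorticity. So is its time reversal.

The theorem is sharp in two respects. Part (a) fails for $p=2$, by conservation of energy. In (b), boundedness cannot be improved to uniform integrability, since the limit would then solve (1.1) by the weak vorticity formulation [Sc].

Let $\mathcal M$ be the space of measure-preserving Borel maps of $\mathbb T^2$, modulo null sets, with the metric $D(\phi,\chi)=\int\operatorname{dist}(\phi(x),\chi(x))\,dx$.

**Theorem 2 (velocity and flow can be prescribed independently).** *Let $1<p<2$, $v\in C([0,T];L^p_\sigma)$, and $\phi\in C([0,T];\mathcal M)$ with $\phi_0=\mathrm{id}$. For every $\varepsilon>0$ there is a $C^\infty$ solution of (1.1) with*
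$$\|u(0)-v(0)\|_{L^p}+\sup_{t\le T}\|u(t)-v(t)\|_{H^{-1}}+\sup_{t\le T}D(\Phi_t,\phi_t)<\varepsilon .$$
*Statement (c) holds for finitely many pairs $(v,\phi)$ with the same $v(0)$.*

Now let $\Xi_0\in L^\infty$ have mean zero, and let the $\sigma_k$ be divergence-free with $\sum_k\|\sigma_k\|_{C^2}<\infty$. Then (1.3) has a unique bounded solution. It is given by $\Xi_t=\Xi_0\circ\phi_t^{-1}$, where $\phi$ is the continuous stochastic flow of measure-preserving homeomorphisms solving
$$d\phi_t=(K*\Xi_t)(\phi_t)\,dt+\sum_k\sigma_k(\phi_t)\circ dW^k_t .$$
See [BFM, §7] and [FP1, §3]. We use only the existence of this flow.

**Theorem 3 (transport noise from deterministic Euler).** *Fix $1<p<2$. There are random initial data $\xi_0^n$, with $\Xi_0+\xi_0^n$ smooth, such that the solutions $(\Xi^n,\xi^n)$ of (1.2) with data $(\Xi_0,\xi^n_0)$, and their flows $\Phi^n$, satisfy almost surely*
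$$\|K*\xi_0^n\|_{L^p}\to0,\qquad \sup_{t\le T}\|\xi^n_t\|_{H^{-2}}\to0,$$
$$\sup_{t\le T}D(\Phi^n_t,\phi_t)\to0,\qquad \sup_{t\le T}\|\Xi^n_t-\Xi_t\|_{L^r}\to0\quad(1\le r<\infty).$$
*The total initial vorticity has the form (1.4) with $\varepsilon=1/n$, and only $s$ is random.*

In particular, the total vorticity converges to $\Xi$, so the conclusion does not depend on how the scales are split.

These theorems rest on a result about point vortices. Vortices $w_a$ with circulations $g_a$ move by $\dot w_a=\sum_{b\ne a}g_bK(w_a-w_b)$. We always use lifts to $\mathbb C$. For $N\ge2$ and nonzero $\gamma_1,\dots,\gamma_N$, put
$$\mathcal X=\{x\in\mathbb C^N:\ x_j-x_k\notin\Lambda\text{ for }j\neq k\},\qquad F_j(x)=\sum_{k\ne j}\gamma_kK(x_j-x_k).$$
We use the maximum norm on $\mathbb C^N$, and set $\kappa_0=e^{-4}/32$.

**Theorem 4 (two extra vortices suffice).** *Let $y\in C^1([0,T];\mathcal X)$ satisfy $\sum_j\gamma_j\dot y_j=0$, and suppose*
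$$\Gamma\ge\kappa_0^{-1}\max_j|\gamma_j|,\qquad \Gamma^2\ge80\sup_{t\le T}\sum_j|\gamma_j|\,|\dot y_j-F_j(y)|. \tag{1.5}$$
*For every $\varepsilon>0$, the vortex system with circulations $\gamma_1,\dots,\gamma_N,\Gamma,-\Gamma$ has a collision-free solution $(x,z_+,z_-)$ on $[0,T]$ with*
$$|x(t)-y(t)|<\varepsilon,\qquad |z_+(t)-z_-(t)|<\varepsilon .$$
*For every large $R$, and every $d>0$ small enough in terms of $R$, the initial state can be chosen as*
$$x(0)=y(0),\qquad z_\pm(0)=y_1(0)-Rd-iad\pm id/2,\qquad\text{for some }a\in(0,1]. \tag{1.6}$$

### 1.3 Scope

Our data are finely tuned and depend on the target over the whole of $[0,T]$. We do not prove that a natural ensemble of small scales, such as a Gaussian one, produces transport noise. Theorem 2 shows that such a result needs an additional hypothesis: the Euler equations and smallness of the small scales in the norms of Theorem 3 imply no closure at all.

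We have no uniform energy bound. For nonzero noise none is possible in Theorem 3, because bounded energy would make $t\mapsto\phi_t$ Lipschitz for $D$. We do not know whether one is possible in Theorem 1(b).

### 1.4 The mechanism

A dipole of circulations $\pm\Gamma$ and width $d$ has speed of order $\Gamma/d$ and impulse $\Gamma d$. By bouncing between two vortices it exerts a force of order $\Gamma^2$, however small $d$ is. The force is repulsive, but on the torus the dipole can approach from any side. The scattering is so sensitive that every itinerary of bounces is realised by some initial impact parameter.

Shadowing chains of near-collisions goes back to Poincaré's solutions of the second species; see [BM]. Singular dipole–vortex scattering is classical [Ar, AGO]. We use Filippov's relaxation [Fi], as does [DG]. Nested-interval shooting also appears in the recent nonuniqueness construction [HQSZ].

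## 2. Scattering in the plane

For a dipole $z_\pm$ with circulations $\pm\Gamma$, write
$$z=\tfrac12(z_++z_-),\qquad q=z_+-z_-,\qquad \mathbf e=-iq/|q| .$$
Alone in the plane, it moves with velocity $\Gamma\mathbf e/(2\pi|q|)$. The position of a point $P$ relative to the dipole is
$$\zeta_P=\frac{P-z}{q}=a_P+ib_P,\qquad\text{so that}\qquad (P-z)\bar{\mathbf e}=|q|(-b_P+ia_P). \tag{2.1}$$

In this section $P$ is a third vortex, of circulation $\kappa\Gamma$, and the kernel is $K_0$. We drop the subscript $P$.

**Lemma 5.** *Let $0<|\kappa|\le\kappa_0$ and $R\ge2$. A solution starting from $\zeta=a_0-iR$, with $0<a_0\le1$, reaches the line $b=R$ transversally and without collision. At that moment $q$ has been multiplied by $e^{i\Theta(a_0)}$. The function $\Theta=\Theta_{\kappa,R}:(0,1]\to\mathbb R$ is continuous, and $|\Theta(a_0)|\to\infty$ as $a_0\to0$.*

*Proof.* Put $w=(\zeta^2-\frac14)^{-1}$ and $\lambda=1+2\kappa a$. Let a prime denote differentiation in the time $s$ defined by $ds=\Gamma\,dt/(2\pi|q|^2)$. The vortex equations read
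$$P'=iq\bar w,\qquad q'=-i\kappa q\bar w,\qquad z'=-iq(1+\kappa\bar\zeta\bar w).$$
Hence $\zeta'=i(1+\lambda\bar w)$, and
$$a'=-2\lambda ab|w|^2,\qquad b'=1+\lambda\operatorname{Re}w,\qquad(\arg q)'=-\kappa\operatorname{Re}w. \tag{2.2}$$
Differentiation shows that $\lambda|q|^2$ is conserved. So is
$$\Psi=\ell(a)+\log\left|\frac{\zeta-1/2}{\zeta+1/2}\right|,\qquad \ell(a)=\int_0^a\frac{d\sigma}{1+2\kappa\sigma},$$
because $a'=-\lambda\partial_b\Psi$ and $b'=\lambda\partial_a\Psi$.

*Confinement.* In the strip $0\le a\le2$ we have $3/5\le\lambda\le7/5$. If also $|b|\ge2$, then $|w|\le1/4$, $\operatorname{Re}w\le0$ and $b'>1/2$. Since $\Psi=0$ on $a=0$, our orbit has $0<\Psi<\ell(1)$. On the line $a=2$,
$$\Psi\ge\ell(1)+\tfrac57-\log\tfrac53>\ell(1).$$
So the orbit stays in $0<a<2$. From $\Psi>0$ we get $|\zeta-\frac12|\ge e^{-4}|\zeta+\frac12|$, and therefore $|w|\le4e^4$. Together with the conservation of $\lambda|q|^2$, this excludes collisions.

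*Passage.* While $b<0$, the coordinate $a$ increases and the orbit stays in a compact set where (2.2) is regular. Suppose this lasted forever. Then $a$ would be a positive constant on the limit set, which forces $b=0$ there. The limit set would thus be an equilibrium on the real axis. Such an equilibrium satisfies $a^2+2\kappa a+\frac34=0$, which has no real root.

So the orbit reaches $b=0$. By the symmetry $(\zeta,s)\mapsto(\bar\zeta,-s)$ it goes on to $a_0+iR$, where $b'>1/2$ and $|q|$ has its initial value. Let $\Theta$ be the total increment of $\arg q$. It is continuous by transversality.

*Divergence.* Our choice of $\kappa_0$ gives $|(\lambda-1)w|\le\frac12$, so $-\operatorname{Re}w\ge\frac12-b'$. The orbit crosses each of the lines $b=\pm2$ once. Let $s_*$ be the time between these crossings. Since $\operatorname{Re}w\le0$ at all other times,
$$\Theta/\kappa=-\int\operatorname{Re}w\,ds\ge s_*/2-4 .$$
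The axis $a=0$ is invariant, with $b'=(b^2-\frac34)/(b^2+\frac14)$. The orbit starting from $-iR$ therefore tends to $-i\sqrt3/2$ and never reaches $b=0$. By continuous dependence, $s_*\to\infty$ as $a_0\to0$. ∎

## 3. From one vortex to the next

We return to the torus and fix $\gamma_j$ and $\Gamma$ as in Theorem 4. By Lemma 5, for each $R\ge2$ there is an interval $I_R=[a_R,1]$, with $a_R>0$, on which each function $\Theta_{\gamma_j/\Gamma,R}$ has oscillation at least $7\pi$.

We use the following terms.

* A *site of type $j$* is a point $P=x_j+\mu$ with fixed $\mu\in\Lambda$, regarded as a function of $x\in\mathcal X$.
* A *leg* is an ordered pair $(P,Q)$ of distinct sites. Its length is $L=|Q-P|$ and its direction is $\mathbf n=(Q-P)/L$.
* A leg is *clear* at $x$ if the segment $[P,Q]$ contains no other site. This is an open condition on $x$.
* An *arrival* at $P$ is a state $(x,z_+,z_-)$ with $b_P=-R$ and $a_P\in I_R$.
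* A *crossing family* at $P$ is a continuous family of arrivals at $P$, indexed by a compact interval, along which $a_P$ takes every value in $I_R$.

If the range of a continuous real function on a compact interval contains $[A,B]$, then some compact subinterval is mapped exactly onto $[A,B]$. We use this repeatedly.

In Sections 3 and 4, $R$ is taken large first, and the dipole width is then taken small in terms of $R$. Constants in $C$ and $O(\cdot)$ depend on neither. Constants in $O_R(\cdot)$ may depend on $R$.

**Lemma 6.** *Let the leg $(P,Q)$ be clear on a compact set $\mathcal K\subset\mathcal X$, with $P$ of type $j$. For every large $R$ there is $\delta_R>0$ with the following property.*

*Take a crossing family at $P$ whose states satisfy $x\in\mathcal K$ and $\delta:=|q|\le\delta_R$. Suppose that continuous arguments of $\mathbf e$ and $\mathbf n$ each oscillate by at most $\pi$ along the family. Then, on a subinterval of parameters, there is a continuous time $t_1>0$ such that the solutions exist on $[0,t_1]$ and their states at time $t_1$ form a crossing family at $Q$.*

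*With $x,\delta,\mathbf e,L,\mathbf n$ evaluated at time $0$,*
$$t_1=\frac{2\pi\delta}{\Gamma}L+O(\delta/R),\qquad q(t_1)=i\delta\mathbf n+O(\delta/R), \tag{3.1}$$
$$x_k(t_1)-x_k=t_1F_k(x)+\mathbf 1_{k=j}\frac{i\Gamma\delta}{\gamma_j}(\mathbf e-\mathbf n)+O(\delta/R). \tag{3.2}$$
*Moreover, $|q(t)|+|x(t)-x(0)|=O_R(\delta)$ on $[0,t_1]$.*

*Proof.* Choose $\eta>0$ such that, on $\mathcal K$, distinct sites are at least $10\eta$ apart, and all sites other than $P,Q$ are at least $10\eta$ from $[P,Q]$. Choose $\alpha>0$ with $\alpha(L+\eta)\le\eta$ on $\mathcal K$. In particular $\alpha\le1/11$. Throughout, $L$ and $\mathbf n$ keep their values at time $0$.

**Step 1: the encounter with $P$.** Centre the triple $(z_+,z_-,P)$ at $P(0)$, divide positions by $\delta\mathbf e(0)$, and divide time by $\delta^2$. While the rescaled time and positions remain bounded, the other vortices have bounded velocity in the original variables. The rescaled triple then solves the planar equations with an additive error $O(\delta)$.

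The planar trajectories of Lemma 5 with $a_0\in I_R$ form a compact collision-free family, and they reach $b=R$ transversally. By Gronwall's inequality, the true solution first reaches $b_P=R$ at a time $t_0=O_R(\delta^2)$ that is continuous in the parameter. On $[0,t_0]$ we have $|q|+|x-x(0)|=O_R(\delta)$, and
$$q_0:=q(t_0)=q(0)\,e^{i\Theta(a_P(0))}(1+O_R(\delta)). \tag{3.3}$$
Interactions within the triple cancel in the time derivative of $\Gamma q+\gamma_jx_j$. Hence
$$x_k(t_0)-x_k(0)=\mathbf 1_{k=j}\frac{\Gamma}{\gamma_j}(q(0)-q_0)+O_R(\delta^2). \tag{3.4}$$

Write $q_0=i\delta_0\mathbf e_0$ with $\delta_0=|q_0|$, and $\mathbf e_0=\mathbf ne^{i\theta}$ with $\theta$ continuous in the parameter. By (3.3), the oscillation of $\theta$ is at least $7\pi-2\pi-O_R(\delta)>4\pi$. After restricting to a subinterval and subtracting a multiple of $2\pi$, we may assume that the range of $\theta$ is exactly $[-\alpha,\alpha]$.

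**Step 2: the flight.** Let $r\le1$ be the distance from $z$ to the nearest site. When $|q|$ is small and $r\ge|q|$, the bounds $|K|\le C\operatorname{dist}(\cdot,\Lambda)^{-1}$ and $|\nabla K|\le C\operatorname{dist}(\cdot,\Lambda)^{-2}$ give
$$|\dot x-F(x)|+|\dot q|\le\frac{C|q|}{r^2},\qquad\left|\dot z-\frac{\Gamma\mathbf e}{2\pi|q|}\right|\le\frac Cr. \tag{3.5}$$
The interaction between $z_+$ and $z_-$ cancels exactly in $\dot q$, because $K$ is odd.

Put $U=\Gamma/(2\pi\delta_0)$ and $t_2=t_0+(L+\eta)/U$. Let $[t_0,t_*]\subset[t_0,t_2]$ be the maximal interval on which
$$|q-q_0|\le\delta_0/4,\qquad|x-x(0)|\le\eta,\qquad r\ge R\delta_0/2. \tag{3.6}$$
These inequalities are strict at $t_0$, and they exclude collisions. On this interval, (3.5) gives $|\dot x|\le CU/R$. For every site $S$ it also gives
$$|\dot z-\dot S-U\mathbf e_0|\le U|q_0/q-1|+CU/R\le U/2. \tag{3.7}$$
Thus $z$ travels a bounded distance, and only boundedly many sites can be the nearest one. Also, $\sigma=(z-S)\cdot\mathbf e_0$ increases at rate at least $U/2$. Therefore
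$$\int_{t_0}^{t_*}\frac{dt}{r^2}\le\frac CU\int_{\mathbb R}\frac{d\sigma}{\max(|\sigma|,R\delta_0/2)^2}\le\frac CR .$$
Inserting this in (3.5), and then in (3.7), we obtain on $[t_0,t_*]$
$$|q-q_0|+\int_{t_0}^t|\dot x-F(x)|\le\frac{C\delta}R,\qquad z(t)=P(0)+U(t-t_0)\mathbf e_0+O(1/R). \tag{3.8}$$

In particular $|x-x(0)|=O(\delta)$, and the first two inequalities in (3.6) remain strict. The point $z$ stays within $3\eta$ of the initial segment $[P,Q]$, so it stays at least $6\eta$ from all sites other than $P$ and $Q$. It also stays at least $R\delta_0$ from $P$, since $(z-P)\cdot\mathbf e_0$ starts at $R\delta_0$ and increases.

**Step 3: arrival at $Q$.** By (2.1) and (3.8),
$$|q|(-b_Q+ia_Q)=Le^{-i\theta}-U(t-t_0)+O(1/R). \tag{3.9}$$
Define
$$\beta=(Q-z)\cdot\mathbf e-R|q|=-|q|(b_Q+R).$$
While $\beta\ge0$ we have $|Q-z|\ge R|q|\ge3R\delta_0/4$, so all of (3.6) remains strict. By (3.9), $\beta$ is positive at $t_0$ and would be negative at $t_2$. Hence $\beta$ has a first zero $t_1\in(t_0,t_*)$. At that time
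$$U(t_1-t_0)=L\cos\theta+O(1/R),\qquad|q|\,a_Q=-L\sin\theta+O(1/R). \tag{3.10}$$

It follows that $|Q-z|\le2\eta$ at $t_1$, so $r=|Q-z|\ge R|q|$. Since $|\dot{\mathbf e}|\le C/r^2$,
$$\dot\beta(t_1)\le-\frac U2+\frac Cr+\frac{CR|q|}{r^2}\le-\frac U2+\frac{CU}R<0 .$$
So $t_1$ and the state at $t_1$ are continuous in the parameter.

By (3.10), $a_Q(t_1)>1$ when $\theta=-\alpha$, and $a_Q(t_1)<0$ when $\theta=\alpha$. Restrict to a subinterval on which the range of $a_Q(t_1)$ is exactly $I_R$. This gives a crossing family at $Q$.

On this subinterval, (3.10) forces $\theta=O(1/R)$. Now (3.1) and (3.2) follow from (3.3), (3.4), (3.8) and (3.10). ∎

## 4. Proof of Theorem 4

### 4.1 Choosing the itinerary

An *excursion* $E$ is a sequence of legs $(P_0,P_1),\dots,(P_{m-1},P_m)$ in which both $P_0$ and $P_m$ are the site $x_1$. It is clear if all its legs are clear. Its total length $L_E$ is a smooth positive function on $\mathcal X$. Define
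$$V^E_j(x)=F_j(x)+\frac{i\Gamma^2}{2\pi\gamma_j}\nabla_{x_j}\log L_E(x).$$
This will be the averaged velocity of the vortices while the dipole repeats $E$.

**Lemma 7.** *There are times $0=T_0<\dots<T_\nu$ with $T_\nu>T$, excursions $E_1,\dots,E_\nu$, and a continuous path $\hat x:[0,T_\nu]\to\mathcal X$ such that:*

* *$\hat x(0)=y(0)$, and $|\hat x-y|<\varepsilon/2$ on $[0,T]$;*
* *on $[T_{l-1},T_l]$, the excursion $E_l$ is clear at $\hat x(t)$ and $d\hat x/dt=V^{E_l}(\hat x)$.*

*Proof.* By translation invariance, every $\nabla\log L_E$ lies in the space $Z=\{g\in\mathbb C^N:\sum g_j=0\}$. Give $Z$ the norm $\|g\|=\sum_{j\ge2}|g_j|$.

Fix $x^*\in\mathcal X$. For each $j\ge2$ and each $c\in\{\pm2,\pm2i\}$, choose $w\in x_j^*-x_1^*+\Lambda$ with $|w-c|\le1/\sqrt2$. Let $E$ go from $x_1^*$ to $x_1^*+w$ and back, visiting in order every site on that segment. Then $E$ is clear at $x^*$. The intermediate sites contribute nothing to $\nabla L_E(x^*)$. Thus $\nabla\log L_E(x^*)$ has $j$-th component $w/|w|^2$, first component $-w/|w|^2$, and all other components zero.

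For every unit vector $\mathbf m$, one of the four choices of $c$ has $\mathbf m\cdot c\ge\sqrt2$. For that choice,
$$\mathbf m\cdot\frac w{|w|^2}\ge\frac{1/\sqrt2}{(2+1/\sqrt2)^2}>\frac1{11}.$$
So for each $j$, the convex hull of the four vectors $w/|w|^2$ contains the disc of radius $1/11$ about $0$. The convex hull of all $4(N-1)$ gradients therefore contains the ball of radius $1/11$ in $Z$. On a neighbourhood of $x^*$ the same excursions remain clear. By continuity of support functions, on a smaller neighbourhood the convex hull still contains the ball of radius $1/12$.

Set
$$g_j(t)=\frac{2\pi\gamma_j}{i\Gamma^2}\big(\dot y_j-F_j(y)\big).$$
Since $\sum\gamma_jF_j=0$, we have $g(t)\in Z$. By (1.5), $\|g(t)\|\le2\pi/80<1/12$. By compactness, we can divide $[0,T]$ into finitely many closed intervals $J$ on each of which
$$\dot y=\sum_E\vartheta_E(t)V^E(y).$$
Here the $\vartheta_E$ are measurable convex weights, and the sum is over finitely many excursions that are clear on a neighbourhood of $y(J)$.

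Subdivide further into intervals of length at most $h$. On each, replace the weights by the indicator functions $\chi_E$ of consecutive subintervals with the same integrals. Then
$$\int_0^t\sum_E(\chi_E-\vartheta_E)V^E(y)\,ds=O(h)$$
uniformly in $t$. By Gronwall's inequality, the solution of $d\hat x/dt=\sum\chi_EV^E(\hat x)$ starting at $y(0)$ stays within $O(h)$ of $y$. Take $h$ small, and continue the last piece slightly beyond $T$. ∎

### 4.2 Following the itinerary

Choose $\rho>0$ so small that the following hold for every $l$. The closed $2\rho$-neighbourhood $\mathcal K_l$ of the arc $\hat x([T_{l-1},T_l])$ lies in $\mathcal X$, and $E_l$ is clear on it. On each ball of radius $2\rho$ centred on that arc, the direction of each leg of $E_l$ varies by less than one radian.

We apply Lemma 6 only to the legs of $E_l$ with the sets $\mathcal K_l$. There are finitely many such cases, so its constants are uniform.

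The states (1.6), with $a\in I_R$, form a crossing family at $x_1$ with $|q|=d$ and $\mathbf e=1$. We consider the solutions that start from them.

**The width at an arrival.** Put $H(x)=\sum_{j<k}\gamma_j\gamma_kG(x_j-x_k)$. The full system conserves
$$H(x)-\Gamma^2G(q)+\Gamma\sum_j\gamma_j\big(G(z_+-x_j)-G(z_--x_j)\big).$$
At an arrival with $x\in\bigcup_l\mathcal K_l$ and width $\delta\le2\delta_R$, the last sum is $O(1/R)$. Also $G(q)=-\frac1{2\pi}\log\delta+\text{const}+O(\delta)$. Hence
$$\delta=d\,B(x)\,(1+O(1/R)),\qquad B(x)=\exp\frac{2\pi\,(H(y(0))-H(x))}{\Gamma^2}. \tag{4.1}$$
This estimate is independent of the number of earlier legs. By (3.1), one leg at most doubles the width. For small $d$, (4.1) then gives $\delta\le Cd\le\delta_R$ again. So the width hypothesis of Lemma 6 persists.

**The effect of one excursion.** Suppose that, starting from an arrival $(x,\delta,\mathbf e)$ at $x_1$, we apply Lemma 6 to the successive legs of an excursion $E$. Let $\mathbf n_1,\dots,\mathbf n_m$ be their directions, and put $\mathbf n_0=\mathbf e$. Summing (3.1) and (3.2) gives
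$$\Delta t=\frac{2\pi\delta}{\Gamma}L_E+O(\delta/R),$$
$$\Delta x_j=F_j\,\Delta t+\frac{i\Gamma\delta}{\gamma_j}\sum_{\substack{0\le s<m\\P_s\text{ of type }j}}(\mathbf n_s-\mathbf n_{s+1})+O(\delta/R).$$
If the preceding excursion was also $E$, then $\mathbf n_0=\mathbf n_m+O(1/R)$, and the sum equals $\nabla_{x_j}L_E+O(1/R)$. With $X=(t,x)$, formula (4.1) then yields
$$\Delta X=d\,Y^E(x)+O(d/R),\qquad Y^E=\frac{2\pi}{\Gamma}B\,L_E\,(1,V^E). \tag{4.2}$$
If the preceding excursion was different, or there was none, (4.2) holds with error $O(d)$.

**Induction.** The first component of $Y^E$ is positive. We can therefore parametrise the graph of $\hat x$ as $\hat X(\tau)$, with $d\hat X/d\tau=Y^{E_l}$ on successive intervals $[\tau_{l-1},\tau_l]$ and $\tau_0=0$. Fix the itinerary in advance: excursion number $k=0,1,\dots$ is $E_l$ when $kd\in[\tau_{l-1},\tau_l)$.

We claim that for $kd\le\tau_\nu$ there are nested compact intervals $J_k\subset I_R$ with the following properties. For $a\in J_k$, the solution performs the first $k$ excursions as in Lemma 6. The final states form a crossing family at $x_1$, along which $\arg\mathbf e$ oscillates by at most $\pi$. Their times and configurations $X_k$ satisfy
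$$\epsilon_k:=\sup_{J_k}|X_k-\hat X(kd)|\le C_1/R, \tag{4.3}$$
with $C_1$ independent of $k$, $R$ and $d$.

This holds for $k=0$. Assume it up to $k$, and let $R$ be so large that $C_1/R\le\rho$. During the next excursion $x$ moves by $O_R(d)$. All configurations of the family therefore stay in a single ball of radius $2\rho$ centred on the relevant arc. So the direction of each leg oscillates by less than one radian. By (3.1), the direction of each arrival oscillates by at most $1+O(1/R)<\pi$. Thus Lemma 6 applies to each leg in turn and produces $J_{k+1}$.

Comparing (4.2) with the equation for $\hat X$ gives
$$\epsilon_{k+1}\le(1+Cd)\,\epsilon_k+Cd/R+Cd^2+Cd\,\mathbf 1_{k\text{ exceptional}}.$$
Here $k$ is exceptional if $[(k-1)d,(k+1)d]$ contains one of $\tau_0,\dots,\tau_\nu$. There are at most $3(\nu+1)$ such indices. The constant $C$ does not depend on $C_1$. For $d\le1/R$, the discrete Gronwall inequality gives (4.3) at step $k+1$, with $C_1$ determined by $C$, $\nu$ and $\tau_\nu$. This proves the claim.

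Take $a$ in the last interval $J_k$. Since $T_\nu>T$, for large $R$ the corresponding solution exists beyond time $T$. At all times $|q|=O_R(d)$, and $(t,x(t))$ lies within $C_1/R+O_R(d)$ of the graph of the Lipschitz path $\hat x$. Taking $R$ large and then $d$ small proves Theorem 4. ∎

## 5. Proof of Theorem 1

Since $p<2$, we have $K\in L^p$. Consequently,
$$y\mapsto K(\cdot-y)\quad\text{is uniformly continuous from }\mathbb T^2\text{ to }L^p. \tag{5.1}$$

### 5.1 From a smooth field to a path of points

**Lemma 8.** *Let $v$ be smooth on $[0,T]\times\mathbb T^2$, divergence-free and of mean zero. There is $A=A(v)$ with the following property. For every $\varepsilon>0$ there are nonzero circulations $\gamma_j$ and a smooth path $y$ in $\mathcal X$ such that, on $[0,T]$,*
$$\sum\gamma_j=0,\qquad\sum\gamma_j\dot y_j=0,\qquad\sum|\gamma_j|\big(1+|\dot y_j-F_j(y)|\big)\le A,$$
$$\Big\|\sum\gamma_jK(\cdot-y_j)-v\Big\|_{L^p}<\varepsilon .$$

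*Proof.* We place positive and negative vortices on alternating parallel lines, so that they cannot collide.

Let $\Omega=\operatorname{curl}v$, and let $\Omega_m$ be its Fourier truncation to $|k|\le m$. Choose $m$ with $\sup_t\|K*\Omega_m-v\|_{L^p}<\varepsilon/2$. Put $M=1+2\sup_t\sum_k|\hat\Omega_k(t)|$.

A unit vector $\mathbf t_*$ of slope $\sqrt2$ satisfies $|k\cdot\mathbf t_*|\ge2c_0/|k|$ for all $k\in\Lambda\setminus\{0\}$, with an absolute constant $c_0>0$. Choose a nearby direction $\mathbf t=w/|w|$, with $w\in\Lambda$, such that $|k\cdot\mathbf t|\ge c_0/|k|$ for $0<|k|\le m$. Dividing Fourier coefficients gives a mean-zero trigonometric polynomial $f$ with
$$\mathbf t\cdot\nabla f=\Omega_m,\qquad\|\partial_tf\|_\infty\le C(v),$$
where $C(v)$ does not depend on $m$.

The map $S_t(x)=x+M^{-1}f(t,x)\mathbf t$ commutes with translations by $\Lambda$ and preserves each line parallel to $\mathbf t$. Its derivative along such a line and its Jacobian both equal $1+\Omega_m/M\in[\frac12,\frac32]$. So it is a diffeomorphism. Changing variables gives
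$$M\int_{\mathbb T^2}\big[K(\cdot-S_t^{-1}g)-K(\cdot-g)\big]\,dg=K*\Omega_m, \tag{5.2}$$
$$\int_{\mathbb T^2}(S_t^{-1}g-g)\,dg=-\frac{\mathbf t}M\int_{\mathbb T^2} f\Big(1+\frac{\mathbf t\cdot\nabla f}M\Big)=0. \tag{5.3}$$

For an integer $n\ge1$, put $h=1/(n|w|)$. The square lattice $h\mathbf t\Lambda=(n\bar w)^{-1}\Lambda$ contains $\Lambda$ with index $h^{-2}$. Let $g$ run over a set of coset representatives, and put $c(t)=h^2\sum_g(S_t^{-1}g-g)$. For each $g$, place

* a vortex of circulation $Mh^2$ at $S_t^{-1}g-c(t)$;
* a vortex of circulation $-Mh^2$ at $g+ih\mathbf t/2$.

Then $\sum\gamma_j=0$, $\sum\gamma_j\dot y_j=0$ and $\sum|\gamma_j|=2M$.

Since $c(t)$ is parallel to $\mathbf t$, the two signs lie on alternating lines at distance $h/2$. Points on the same line are at least $2h/3$ apart. Hence
$$|F_j(y)|\le CMh^2\sum_{k\ne j}\operatorname{dist}(y_j,y_k)^{-1}\le CM,\qquad|\dot y_j|\le4\|\partial_tf\|_\infty/M .$$
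This gives a bound $A$ independent of $m$ and $h$.

Finally, let $h\to0$. By (5.3), $c\to0$ uniformly. By (5.1), the Riemann sums $\sum\gamma_jK(\cdot-y_j)$ converge to (5.2) in $L^p$, uniformly in $t$. ∎

### 5.2 From point vortices to smooth solutions

The next lemma is the periodic version of the localisation theorem of Marchioro and Pulvirenti [MP]. We include a proof, using higher moments as in [ISG].

**Lemma 9.** *Let $(w_a)$ be a collision-free vortex solution on $[0,T]$, with nonzero circulations $g_a$ of sum zero. Let $\varrho$ be a smooth radial probability density supported in the unit disc, and put $\varrho_\epsilon=\epsilon^{-2}\varrho(\cdot/\epsilon)$. Write the solution of (1.1) with data $\sum g_a\varrho_\epsilon(\cdot-w_a(0))$ as $\sum g_a\mu_a(t)$, where each probability density $\mu_a$ is transported by $u$. Then the support of $\mu_a(t)$ shrinks to $w_a(t)$ as $\epsilon\to0$, uniformly on $[0,T]$.*

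*Proof.* Let $r_0<1/10$ be less than one tenth of the least distance between the vortices on $[0,T]$. Work on the maximal time interval on which each $\mu_a$ is supported in the closed disc of radius $r_0$ about $w_a(t)$. On that disc,
$$u=g_aK_0*\mu_a+u_a^{\rm ext},$$
where $u_a^{\rm ext}$ is Lipschitz uniformly in $\epsilon$.

Let $c_a$ be the centre of mass of $\mu_a$, so that $\dot c_a=\int u_a^{\rm ext}\mu_a$. Measure positions from $c_a$, and put $m_k=\int|x|^k\mu_a$. We have
$$x\cdot K_0(x-y)=y\cdot K_0(x-y),\qquad|x\cdot K_0(x-y)|\le\frac{\min(|x|,|y|)}{2\pi|x-y|}. \tag{5.4}$$
The external field contributes at most $C_km_k$ to $\dot m_k$. After symmetrisation, the self-interaction contributes
$$\frac{kg_a}2\iint\big(|x|^{k-2}-|y|^{k-2}\big)\,x\cdot K_0(x-y)\,\mu_a(x)\mu_a(y)\,dx\,dy .$$
This vanishes for $k=2$. For $k\ge3$ it is at most $C_km_1m_{k-3}$, by (5.4). Gronwall's inequality gives, in turn,
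$$m_2\le C\epsilon^2,\quad m_1\le C\epsilon,\quad m_3\le C\epsilon,\quad m_6\le C\epsilon^2,\quad m_9\le C\epsilon^3 .$$
Since $K$ is odd, $\dot c_a=\sum_{b\ne a}g_bK(c_a-c_b)+O(\epsilon)$. Hence $|c_a-w_a|\le C\epsilon$.

Fix $r_1>0$, and consider a particle $x$ of the support with $|x|\ge2r_1$. By (5.4), the mass in $\{|y|\le r_1\}$ gives it a radial velocity at most $Cm_1/r_1^2$. The remaining mass is at most $m_9/r_1^9$ and has density at most $C\epsilon^{-2}$. By the inequality $\|K_0*f\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}$, it contributes at most $C(r_1)\epsilon^{1/2}$. Therefore
$$\frac d{dt}|x|\le C|x|+C(r_1)\epsilon^{1/2}\qquad\text{whenever }|x|\ge2r_1 .$$
So the support has radius at most $e^{CT}\big(2r_1+TC(r_1)\epsilon^{1/2}\big)$ about $c_a$. Taking $r_1$ small and then $\epsilon$ small shows that the maximal interval is $[0,T]$, and proves the lemma. ∎

### 5.3 Conclusion

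Mollifying in space and taking Bernstein polynomials in time reduces Theorem 1 to smooth $v$. Applied with the same parameters to several targets, this preserves equality of their initial values.

For smooth $v$, take $A$ from Lemma 8 and set $\Gamma=\max(A/\kappa_0,\sqrt{80A})$. Given $\varepsilon$, take the path $y$ of Lemma 8 with error less than $\varepsilon/3$.

By Theorem 4 and (5.1), there is a vortex solution whose velocity field
$$\sum_j\gamma_jK(\cdot-x_j)+\Gamma\big(K(\cdot-z_+)-K(\cdot-z_-)\big)$$
is within $2\varepsilon/3$ of $v$ in $C([0,T];L^p)$. Fix this solution. By Lemma 9 and (5.1), a smooth Euler solution lies within $\varepsilon/3$ of it. Its vorticity has $L^1$ norm at most $A+2\Gamma$. This proves (a) and (b).

For (c), use the same $M,m,\mathbf t,h$ and $\Gamma$ for all the targets. The circulations and the initial configuration $y(0)$ are then common to all of them. Next use the same $R$ and $d$ in Theorem 4, and the same $\epsilon$ in Lemma 9. By (1.6), the initial vorticities differ only by a vertical translation of the dipole, of length at most $d$. ∎

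## 6. Prescribing the flow

The next lemma uses approximation by permutations of squares, as in [Sh, BG]. Performing the transpositions one at a time keeps the stream function small.

**Lemma 10.** *Let $\chi\in C([0,T];\mathcal M)$ with $\chi_0=\mathrm{id}$, and let $0<\epsilon<1$. There is a smooth function $\psi(t,x)$, vanishing near $t=0$, such that the flow $\Sigma_t$ of $\nabla^\perp\psi$ satisfies*
$$\sup_t\|\psi(t)\|_{L^2}\le\epsilon,\qquad\sup_tD(\Sigma_t,\chi_t)\le6\epsilon .$$

*Proof.* Choose $m$ such that $D(\chi_t,\chi_s)\le\epsilon$ whenever $|t-s|\le T/m$, and put $t_l=lT/m$. Divide the torus into $n^2$ equal squares $A_c$. A permutation of the squares acts on the torus by translations.

*Approximation by permutations.* For $f\in\mathcal M$, the matrix $n^2|A_c\cap f^{-1}A_{c'}|$ is doubly stochastic. By Birkhoff's theorem, it is an average of permutation matrices $\pi$. The corresponding average of $D(\pi,f)$ is at most
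$$\frac{\sqrt2}n+n^2\sum_c\int_{A_c}\int_{A_c}\operatorname{dist}(f(x),f(x'))\,dx\,dx'.$$
This tends to zero by continuity of translations in $L^1$. So for all large $n$ there are permutations $\pi_l$ with $\pi_0=\mathrm{id}$ and $D(\pi_l,\chi_{t_l})\le\epsilon$.

*Passing from $\pi_{l-1}$ to $\pi_l$.* Treat the cycles of $\pi_l\pi_{l-1}^{-1}$ one after another. For a cycle $c_1\to c_2\to\dots\to c_k\to c_1$, swap the contents of $c_1$ with those of $c_2$, then with those of $c_3$, and so on up to $c_k$. This uses at most $n^2$ swaps in total. After each swap, the contents of all squares but at most one are in their old or their new position.

*Realising a swap.* Inside each square choose a smoothly bounded closed topological disc $B_c$ of area $(1-\epsilon)n^{-2}$. Join $B_c$ to $B_{c'}$ by an arc that avoids the other discs. A thin neighbourhood of their union with the arc is a smooth disc $\mathcal D$, of area at most $3n^{-2}$, disjoint from the other discs.

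There is an area-preserving diffeomorphism of $\mathcal D$ onto a round disc that takes $B_c$ and $B_{c'}$ to two sets exchanged by the half-turn. To obtain it, start with any orientation-preserving diffeomorphism onto such a configuration with the correct areas. The two area forms then have equal integrals over $\mathcal D$, $B_c$ and $B_{c'}$. Their difference therefore has a primitive whose pullback to the three boundary circles vanishes. Moser's argument [Mo] corrects the map while preserving these circles.

The half-turn, cut off near the boundary, is generated in unit time by a compactly supported stream function bounded by $C|\mathcal D|$. Its pullback exchanges $B_c$ and $B_{c'}$ exactly and fixes the other discs.

Perform the swaps successively within $[t_{l-1},t_l]$, each in time $T/(mn^2)$ and with a smooth time cutoff. At each time, $|\psi|\le Cm/T$ and the support of $\psi$ has area at most $3n^{-2}$. Hence $\|\psi(t)\|_{L^2}\le Cm/(Tn)$.

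For $t\in[t_{l-1},t_l]$, outside a set of measure at most $\epsilon+3n^{-2}$, the point $\Sigma_t(x)$ lies within $\sqrt2/n$ of $\pi_{l-1}(x)$ or of $\pi_l(x)$. Therefore
$$D(\Sigma_t,\chi_t)\le D(\pi_{l-1},\chi_t)+D(\pi_l,\chi_t)+\epsilon+C/n\le5\epsilon+C/n .$$
Take $n$ large. ∎

**Proof of Theorem 2.** Since $L^p\subset H^{-1}$, we may assume that $v$ is smooth, as in §5.3. Let $\Phi^v$ be its flow, and apply Lemma 10 to $\chi_t=(\Phi^v_t)^{-1}\circ\phi_t$. Then $\Phi^v_t\circ\Sigma_t$ is the flow $\Phi^b_t$ of the smooth field
$$b=v+\nabla^\perp\big(\psi\circ(\Phi^v_t)^{-1}\big).$$
We have $b(0)=v(0)$. Since $\Phi^v_t$ preserves area,
$$\|b(t)-v(t)\|_{H^{-1}}\le C\epsilon,\qquad D(\Phi^b_t,\phi_t)\le6\epsilon\operatorname{Lip}(\Phi^v_t).$$
Fix $\epsilon$ small, and apply Theorem 1 to $b$. Since $\Phi_t$ preserves area, the lifted flows satisfy
$$\frac d{dt}\int|\Phi_t-\Phi^b_t|\le\|u-b\|_{L^1}+\operatorname{Lip}(b)\int|\Phi_t-\Phi^b_t| .$$
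So a sufficiently close approximation $u$ of $b$ has all the required properties. For finitely many targets, the fields $b$ have a common initial value, and Theorem 1(c) applies. ∎

**Proof of Theorem 3.** Almost surely, $t\mapsto\Xi_0\circ\phi_t^{-1}$ is continuous in $L^r$ for every $r<\infty$. Thus $(K*\Xi,\phi)$ is a random element of the separable metric space
$$\big\{(v,\chi)\in C([0,T];L^p_\sigma)\times C([0,T];\mathcal M):\ v(0)=K*\Xi_0,\ \chi_0=\mathrm{id}\big\}.$$

For each $n$, choose finitely many balls of radius $1/n$ whose union has probability at least $1-2^{-n}$. Apply Theorem 2 to their centres, with $\varepsilon=1/n$ and data of the form (1.4). Let $\omega^n$ be the solution assigned to the first ball that contains $(K*\Xi,\phi)$, or to the first ball of the list if none does. By the Borel–Cantelli lemma, almost surely
$$\|K*(\omega_0^n-\Xi_0)\|_{L^p}+\sup_t\|\omega^n_t-\Xi_t\|_{H^{-2}}+\sup_tD(\Phi^n_t,\phi_t)\to0 .$$

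Put $\Xi^n_t=\Xi_0\circ(\Phi^n_t)^{-1}$ and $\xi^n=\omega^n-\Xi^n$. This pair solves (1.2), and $\Xi^n_t\circ\Phi^n_t=\Xi_0=\Xi_t\circ\phi_t$. For any Lipschitz function $f$, preservation of measure gives
$$\|\Xi^n_t-\Xi_t\|_{L^1}=\|\Xi_t\circ\phi_t-\Xi_t\circ\Phi^n_t\|_{L^1}\le2\|\Xi_t-f\|_{L^1}+\operatorname{Lip}(f)\,D(\Phi^n_t,\phi_t).$$
The set $\{\Xi_t:t\le T\}$ is compact in $L^1$, so finitely many Lipschitz functions approximate it to any given accuracy. Hence $\Xi^n\to\Xi$ in $C([0,T];L^1)$. The uniform $L^\infty$ bound extends this to every $L^r$ with $r<\infty$. Finally, $\xi^n=(\omega^n-\Xi)+(\Xi-\Xi^n)$ tends to zero in $C([0,T];H^{-2})$. ∎
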